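\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{claim}[theorem]{\bf Claim}
\newcommand{\qed}{\hfill$\Box$}
\newcommand{\proof}{{\it Proof: }}
\newcommand{\calP}{{\cal P}}
\newcommand{\calQ}{{\cal Q}}
\newcommand{\hmax}{h_{\max}}
\newcommand{\load}{{\rm load}}
\newcommand{\LP}{{\rm LP}}

\title{Routing and Scheduling with Constant Congestion\\ on Networks of Bounded Treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We are given an undirected network and a collection of demands, each consisting of two end-points and a bandwidth requirement. A demand must be sent along a single path. Linear programming finds a routing in which demands may be split among many paths, and the basic question is how much extra bandwidth is needed to remove the splitting. In general graphs, the known rounding loses a factor of $O(\log n/\log\log n)$, and a constant factor is impossible. Constant bounds were known for outerplanar and series-parallel networks and a few related families.

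We prove a constant bound for all networks of bounded treewidth. In a network of treewidth $k$, any fractional routing can be rounded in deterministic polynomial time so that each edge carries at most $2^{O(k)}$ times its fractional load, plus $O(k^3)$ times the largest demand that used it. This gives a constant factor approximation algorithm for congestion minimization, with arbitrary capacities and demands. It also shows that the integer and fractional flow-cut gaps of these networks agree up to a constant. Secondly, we study throughput maximization with arbitrary profits on multiple networks of bounded treewidth. We obtain a $(1-\epsilon)$ fraction of the optimal profit with constant congestion, and a constant factor approximation without any violation when the demands are sufficiently narrow.
\end{abstract}

\section{Introduction}
Consider an undirected graph $G$ on $n$ vertices, in which each edge $e$ offers a bandwidth (or {\em capacity}) $c(e)$. A {\em demand} $a$ consists of two end-points and a bandwidth requirement (or {\em height}) $h(a)$. A {\em routing} assigns a path to each demand. The {\em load} of an edge is the total height of the demands crossing it, and the {\em congestion} is the largest ratio of load to capacity.

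Two problems arise. In {\em congestion minimization}, all the demands must be routed. In {\em throughput maximization}, the demands carry profits, and we route a most profitable subset within the capacities. Chakaravarthy, Roy and Sabharwal \cite{CRS} studied a version of the latter with several networks, in which each demand has access to some of them. They gave distributed constant factor algorithms when all the networks are trees of uniform capacity.

In a tree, the end-points of a demand determine its path. Once the network has cycles, the paths must be chosen as well. One can compute an optimal {\em fractional} routing, which may split demands, and then round it. Randomized rounding loses a factor of $O(\log n/\log\log n)$ in the congestion \cite{RT}. In general graphs, neither the integrality gap nor, under a standard complexity assumption, the approximation ratio is bounded by a constant \cite{AZ,ACGKTZ}. It is therefore natural to ask which networks admit a constant loss. We answer the question affirmatively for networks of bounded treewidth.\\

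\noindent
{\bf Routing All the Demands: }Let $\hmax$ denote the largest height. An additive loss of $O(\hmax)$ suffices when the demands share a source \cite{DGG}, and when the network is a ring \cite{SSW}. Alem\'an Espinosa and Kumar \cite{AK} extended this to outerplanar networks, and Alem\'an Espinosa and Schlomberg \cite{AS} improved the loss there to $2\hmax$.

For unit heights, Chekuri, Shepherd and Weibel \cite{CSW} showed that the cut condition implies a routing of constant congestion in series-parallel networks and in networks of bounded outerplanarity. They conjectured that the congestion needed by integral routings under the cut condition (the {\em integer flow-cut gap}) is controlled by the corresponding fractional gap. All the above families of networks have bounded treewidth. However, we know of no earlier constant bound for networks of treewidth three, even with unit heights.\\

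\noindent
{\bf Throughput Maximization: }For unit heights and unit profits, Chekuri, Naves and Shepherd \cite{CNS} gave a constant factor approximation in networks of bounded treewidth, and Ene et al.\ \cite{EMPR} improved the ratio to $O(k^3)$ for treewidth $k$. These algorithms discard demands and charge them to an equal order of routed ones, an argument that does not survive arbitrary profits. With profits, constant factors are known for trees \cite{CMS,Harb} and for outerplanar networks \cite{NSX}.\\

\noindent
{\bf Our Contributions: }We make two contributions. The first is a rounding theorem. Given a fractional routing, let $f(e)$ be its load on $e$, and let $\hmax(e)$ be the largest height of a demand that it sends through $e$.
\begin{quote}
{\bf Main result}: In a network of treewidth $k$, any fractional routing can be converted in deterministic polynomial time into a routing whose load on each edge $e$ is at most
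\[
5(k+1)^2\,3^{k+1}\cdot f(e)\;+\;16(k+1)^3\cdot \hmax(e).
\]
\end{quote}
This yields a $2^{O(k)}$-approximation algorithm for congestion minimization, with no assumption relating heights and capacities. It also shows that the integer flow-cut gap is at most $2^{O(k)}$ times the fractional gap, which is the relation conjectured in \cite{CSW} for every class of bounded treewidth.

The second contribution concerns the problem of \cite{CRS} on networks of treewidth $k$, with arbitrary profits, heights, capacities and access sets. If $\hmax$ is at most the smallest capacity $c_{\min}$, we obtain $(1-\epsilon)$ times the optimal profit with congestion $2^{O(k)}\log(1/\epsilon)$. If $\hmax\leq 2^{-Ck}c_{\min}$, for a suitable constant $C$, we obtain a $2^{O(k)}$-approximation that violates no capacity.

Our algorithms are centralized, and we make no claim about communication rounds. We also do not obtain a constant factor for arbitrary profits when the heights are as large as the capacities and no violation is allowed. That case remains open.\\

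\noindent
{\bf Proof Techniques and Discussion: }A reduction to trees by the usual embeddings is not available, since even series-parallel graphs require distortion $\Omega(\log n)$ \cite{GNRS}. Instead, we round from the top of a decomposition downwards. At each node, a basic solution of a small linear system leaves only $O(k^2)$ demands split, as in \cite{KLR}. The difficulty is that these errors add up over the levels.

Our first technical contribution is a way of paying for the errors. A demand can be split at a node only if the node closes a cycle, and the error can be repaired along that cycle. Using randomly pruned Steiner trees, we show that all the nodes can be given such {\em repair flows} at a total load of $O(k)$ per edge. This is a fractional relative of the sparse cycle bases studied by Geniet and Giocanti \cite{GG}.

The top-down rounding handles only {\em local} demands, whose end-points and flow are tied to one node. Our second technical contribution replaces an arbitrary demand by a chain of local ones, using only a constant multiple of its own flow. We divide the flow into stretches; in each stretch, the flow either mixes well or separates into two narrower flows. The induction is in the spirit of the path systems of Boja\'nczyk and Pilipczuk \cite{BP}.

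For throughput, we must also choose the demands. We write the fractional solution as an average of shortest path routings. Shortest paths in a graph of bounded treewidth overlap in only linearly many ways, by an argument of Krauthgamer, Nguyen and Zondiner \cite{KNZ}. This allows us to apply the quasi-uniform sampling method of Varadarajan \cite{Var} and Chan et al.\ \cite{CGKS} to all the routings at once. The selected demands can be routed fractionally, and the main result completes the algorithm.

\section{Problem Definition}
A network $G=(V,E)$ is an undirected graph without loops; parallel edges are allowed. It comes with a tree decomposition of width at most $k\geq 1$. (For fixed $k$, one can be found in linear time \cite{Bod}.) Throughout, we write $w=k+1$, so that every bag has at most $w$ vertices. We assume that networks are connected, since components can be treated separately. Each demand $a$ has two distinct end-points and a height $h(a)>0$. All the input numbers are rational.

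A {\em unit flow} between $u$ and $v$ is a probability distribution $\phi$ on $u$--$v$ paths. Its load $\phi(e)$ is the probability that the path contains $e$. A {\em fractional routing} gives each demand $a$ a unit flow $\phi_a$ between its end-points, and its load is $f(e)=\sum_a h(a)\phi_a(e)$. A {\em routing} is the special case in which each $\phi_a$ is a single path.

{\it Notation: }Inequalities between load vectors are meant edge by edge. Unit flows from $u$ to $v$ and from $v$ to $v'$ can be concatenated and shortcut, giving a unit flow from $u$ to $v'$ whose load is at most the sum of their loads. By flow decomposition, we may assume that each unit flow uses at most $|E|$ paths.

\section{Decompositions and Repair Flows}
\label{sec:decomp}
We first put the tree decomposition in a convenient form. We then construct the flows that will absorb the rounding errors.

\subsection{Connected Decompositions}
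A {\em decomposition} of $G$ is a rooted binary tree whose leaves are the edges of $G$. For a node $x$, the {\em piece} $G_x$ is the subgraph formed by the edges below $x$. Its {\em boundary} $\partial_x$ consists of the vertices of $G_x$ incident to an edge outside $G_x$. For an internal node $x$ with children $y$ and $z$, define
\[
X_x=\partial_y\cup\partial_z \qquad\mbox{and}\qquad Z_x=V(G_y)\cap V(G_z)=\partial_y\cap\partial_z .
\]
For a leaf $x$, let $X_x$ consist of the two ends of the edge. Note that $\partial_x\subseteq X_x$ in both cases, and that $X_x\cap V(G_c)=\partial_c$ for each child $c$ of $x$.

\begin{lemma}
\label{lem:decomp}
We can construct in polynomial time a decomposition in which every piece $G_x$ is connected and $|X_x|\leq w$.
\end{lemma}
\proof
Root the tree decomposition, and order the vertices by the depth of the highest bag containing them. Consider a connected vertex set $D$ whose outside neighbors $N(D)$ all precede all the vertices of $D$; initially, $D=V$. We build a tree for the set $E(D)$ of edges having an end in $D$.

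Let $v$ be the first vertex of $D$. The components $D_1,\ldots,D_s$ of $D-v$ satisfy the same condition as $D$. The set $E(D)$ is partitioned into $E(D_1),\ldots,E(D_s)$ and the single edges from $v$ to $N(D)$. Build trees for these parts recursively and join them by an arbitrary binary tree. Each part is connected and contains $v$, so any union of parts is connected. The boundary of such a union lies in $N(D)\cup\{v\}$.

The bags meeting $D$ form a subtree, whose root is the highest bag of $v$. The bags containing a vertex $u\in N(D)$ form a subtree that meets the former one and whose root is no deeper. Hence $u$ lies in the highest bag of $v$, and $|N(D)\cup\{v\}|\leq w$.
\qed

We fix this decomposition. Since the pieces are connected, every set $Z_x$ is non-empty.

\subsection{Repair Flows}
At a node $x$, we shall need to move a few demands from one vertex of $Z_x$ to another, inside a prescribed child. The next lemma reserves bandwidth for this at all the nodes simultaneously. Its bound does not depend on the depth of the decomposition.

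\begin{lemma}
\label{lem:repair}
We can compute in polynomial time a vector $\gamma_x\geq 0$ on $E$ for each internal node $x$, with the following properties. (i) For each child $c$ of $x$ and all $u,v\in Z_x$, there is a unit flow between $u$ and $v$ in $G_c$ with load at most $\gamma_x$. (ii) For every edge $e$, we have $\sum_x\gamma_x(e)\leq 4w$.
\end{lemma}
\proof
The requirements form a linear program of polynomial size, so it suffices to prove existence. We define, from the leaves upwards, a random tree $T_x\subseteq G_x$ that contains $\partial_x$ and has all its leaves in $\partial_x$. For a leaf $x$, it is the minimal subtree containing $\partial_x$. For the root, whose boundary is empty, it is the empty tree.

Let $x$ have children $y$ and $z$. For $c\in\{y,z\}$, cut $T_c$ at the vertices of $\partial_c$ and at the vertices of degree at least three. This divides $T_c$ into fewer than $2w$ paths, which we call {\em segments}. Let $S_c$ be the minimal subtree of $T_c$ containing $Z_x$. It is a union of segments.

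The graph $T_y\cup T_z$ is connected and contains $X_x$. This remains true if we delete the edges and the inner vertices of any one segment of $S_y$. Indeed, the inner vertices are not in $X_x$, and each of the two remaining parts of $T_y$ contains a vertex of $Z_x$, and so meets $T_z$. The same holds for the segments of $S_z$. If $S_y\cup S_z$ has a segment, delete one chosen uniformly at random. Let $T_x$ be a minimal subtree of the remaining graph containing $\partial_x$.

Define $\gamma_x(e)=\Pr[e\in S_y\cup S_z]$. The $u$--$v$ path in the random tree $S_c$ is a unit flow as required in (i). For (ii), suppose that $e$ belongs to the child $c$ of $x$. There are fewer than $4w$ segments to choose from, so
\[
\Pr[e\in T_c]-\Pr[e\in T_x]\;\geq\;\frac{\gamma_x(e)}{4w}.
\]
Sum this over the ancestors $x$ of the leaf $e$. The left side telescopes to at most $1$, and $\gamma_x(e)=0$ at all the other nodes.
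\qed

\section{Rounding Local Demands}
\label{sec:local}
A {\em token} consists of a node $x$, two {\em ends} in $X_x$, and a demand $a$ called its {\em owner}. Its height is $h(a)$. A {\em flow} for the token is a unit flow between its ends that lies in $G_x$. The load of a collection of token flows is their sum, weighted by the heights. We show that tokens can be routed with a purely additive loss.

\begin{lemma}
\label{lem:local}
Suppose that a collection of tokens has flows of total load at most $f$. Then we can find in polynomial time an edge set $H_a$ for each owner $a$, connecting the ends of every token of $a$, such that
\[
\sum_{a\,:\,e\in H_a}h(a)\;\leq\; f(e)+4w^3\hmax\qquad\mbox{for all $e\in E$.}
\]
\end{lemma}
\proof
We process the internal nodes from the root downwards. Processing a node replaces its tokens by tokens at its children. We maintain two invariants.
\begin{itemize}
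\item[(a)] View the current tokens of an owner as edges joining their ends. Then these edges connect the ends of each original token of that owner.
\item[(b)] The current tokens have flows of total load at most $f+w^2\hmax\sum_x\gamma_x$, where the sum is over the processed nodes.
\end{itemize}
Invariant (b) is a linear program with fixed right side, and we solve it afresh before each step. This keeps all the numbers of polynomial length.

Consider a node $x$ with children $y$ and $z$. For each owner, first discard tokens at $x$ as long as they contain a loop or a cycle. This preserves both invariants, and leaves fewer than $w$ tokens per owner at $x$. Thus the number of tokens stays polynomial.

Cut every flow path of a token at $x$ at its vertices in $Z_x$. Each resulting subpath lies in one child $G_c$ and joins two distinct vertices $u,v\in\partial_c$. We call $(c,\{u,v\})$ its {\em type}. There are at most $w^2$ types. The sequence of types along a path is its {\em itinerary}; it contains no type twice. Give each subpath a weight equal to the height of the token times the probability of the path. For a type $\tau$, let $F_\tau$ be the total weight of the subpaths of type $\tau$. If $F_\tau>0$, let $g_\tau$ be the unit flow that draws these subpaths in proportion to their weights. The tokens at $x$ have total load $\sum_\tau F_\tau g_\tau$.

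Introduce a variable $\xi(t,I)\geq 0$ for each token $t$ at $x$ and each itinerary $I$ used by its flow. Writing $h(t)$ for the height of $t$, consider the system
\[
\sum_I\xi(t,I)=1\quad\mbox{for each $t$},\qquad\qquad
\sum_t\;\sum_{I\ni\tau}h(t)\,\xi(t,I)=F_\tau\quad\mbox{for each $\tau$}.
\]
The current flows give a solution. Take a basic solution. It has at most one positive variable per equation, so at most $w^2$ tokens are {\em split} between two or more itineraries. Define the {\em share} of $t$ to be the vector
\[
h(t)\sum_I\xi(t,I)\sum_{\tau\in I}g_\tau .
\]
The shares add up to $\sum_\tau F_\tau g_\tau$.

If $t$ is not split, replace it by one token for each type $\tau=(c,\{u,v\})$ in its itinerary. This token is placed at $c$, has ends $u$ and $v$, and uses the flow $g_\tau$. The new tokens have total load equal to the share of $t$. Now let $t$ be split, with ends $u$ and $v$. We consider two cases.

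{\it Case 1: }Some child $G_c$ contains both $u$ and $v$. Replace $t$ by one token at $c$ with the same ends. To define its flow, draw $I$ with probability $\xi(t,I)$. If $I$ consists of a single type $\tau$ in $c$, follow $g_\tau$. Otherwise, we reach a vertex $u'\in Z_x$ from $u$ as follows. If $u\in Z_x$, take $u'=u$. If not, the first type $\tau$ of $I$ lies in $c$ and leads to a vertex $u'\in Z_x$, and we follow $g_\tau$. In the same way, use the last type of $I$ to reach a vertex $v'\in Z_x$ from $v$. Join $u'$ to $v'$ by the repair flow in $G_c$ given by Lemma \ref{lem:repair}.

{\it Case 2: }Neither child contains both ends; say $u$ lies only in $G_y$ and $v$ only in $G_z$. Fix $z_0\in Z_x$. Replace $t$ by a token at $y$ with ends $u,z_0$ and a token at $z$ with ends $z_0,v$. For the former, draw $I$, follow its first type to $Z_x$, and continue to $z_0$ by a repair flow in $G_y$. For the latter, use the last type of $I$ and a repair flow in $G_z$.

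In both cases, the new load is at most the share of $t$ plus $h(t)\gamma_x$; in Case 2, this is because $G_y$ and $G_z$ have no edge in common. As at most $w^2$ tokens are split, both invariants are preserved.

At the end, all the tokens are at leaves. A token with distinct ends at the leaf $e$ sends its entire flow along $e$. Let $H_a$ consist of the edges at which $a$ owns such a token. The lemma follows from the invariants and Lemma \ref{lem:repair}(ii).
\qed

\section{Replacing a Demand by Local Demands}
\label{sec:chain}
An end-point of a demand may lie deep inside a piece, and its flow may cross many boundaries on the way out. We wish to fix one vertex on each boundary and to let the demand hop between these vertices. A single path of the flow will not do, since it may carry a negligible part of the flow. We first solve the problem in a layered network.

\subsection{Chains in Layered Networks}
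Let $L_0,\ldots,L_m$ be disjoint sets, called {\em layers}. A {\em bundle of width $q$} is a probability distribution on sequences $(y_0,\ldots,y_m)$ with $y_j\in L_j$, whose support uses at most $q$ vertices of each layer. Let $\mu(v)$ be the probability that the sequence contains the vertex $v$. For vertices $u$ and $v$ in consecutive layers, let $\mu(uv)$ be the probability that it contains both. We regard the pairs $uv$ as the edges of an undirected network with capacities $\mu$.

A {\em hop at time $j\geq 1$} is a pair of vertices in $L_{j-1}\cup L_j$, together with a unit flow between them that uses only the layers up to $L_j$. A {\em chain} is a sequence of hops, each starting where the previous one ends. Its load is the sum of the loads of the hops. A single vertex counts as a chain with no hops.

\begin{lemma}
\label{lem:chain}
Given a bundle of width $q$, we can find in polynomial time a chain from a vertex $u\in L_0$ to a vertex $v\in L_m$, such that $\mu(u),\mu(v)\geq 3^{1-q}$ and the load is at most $C_q\,\mu$, where $C_q=q^23^q$.
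\end{lemma}
\proof
We use induction on $q$. If $q=1$, the bundle is a single sequence, and its edges form the chain. Let $q\geq 2$, and put $\eta=3^{1-q}$ and $\delta=\eta/(2q)$. Call a vertex $v$ {\em major} if $\mu(v)\geq\eta/q$. For $i<j$, call the interval $[i,j]$ {\em mixed} if any two major vertices of $L_j$ are joined by a flow of value $\delta$ that respects $\mu$ and uses only $L_i,\ldots,L_j$.

\begin{claim}
\label{clm:unmixed}
Suppose that $i=j$ or that $[i,j]$ is not mixed. Then there is a chain from $L_i$ to $L_j$ that uses only $L_i,\ldots,L_j$, has load at most $3C_{q-1}\,\mu$, and whose two ends have $\mu$-value at least $\eta$.
\end{claim}

To prove the claim for $i=j$, take the most probable vertex of $L_i$; its probability is at least $1/q\geq\eta$. For $i<j$, there is a cut of capacity less than $\delta$ in $L_i\cup\cdots\cup L_j$ that separates two major vertices. Restrict the sequences to $[i,j]$. Those crossing the cut have total probability less than $\delta$. Each side of the cut contains a major vertex, and $\eta/q>\delta$, so each side contains an entire sequence of the support. Hence each side has at most $q-1$ of the used vertices in every layer.

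The sequences lying entirely on one of the two sides have probability at least $(1-\delta)/2\geq 1/3$. Conditioning on this event gives a bundle of width $q-1$, and multiplies probabilities by at most $3$. The claim follows by induction.

Now let $i_0=0$, and let $i_{r+1}$ be the least $j>i_r$ for which $[i_r,j]$ is mixed. Stop at the first index $i_s$ for which no such $j$ exists. Claim \ref{clm:unmixed} gives a chain over $[i_r,i_{r+1}-1]$ for each $r<s$, and a chain over $[i_s,m]$.

We link the $r$th chain to the next one by two hops at time $i_{r+1}$. The $r$th chain ends at a vertex $v$ with $\mu(v)\geq\eta$. Some edge from $v$ to a vertex $v'$ of the next layer has $\mu(vv')\geq\eta/q$, and so $v'$ is major. The first hop follows this edge, at a load of at most $(q/\eta)\mu$. The second hop leads from $v'$ to the start of the next chain, which is also major. Since $[i_r,i_{r+1}]$ is mixed, it can be routed within this interval at a load of at most $\mu/\delta$.

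The intervals $[i_r,i_{r+1}]$ and $[i_s,m]$ have no edges in common. Therefore, the total load is at most $\mu$ times
\[
3C_{q-1}+\frac{3q}{\eta}=\left((q-1)^2+q\right)3^q\leq C_q .
\]
The tests for mixing are maximum flow computations. The recursion has depth $q$, and the calls at any one depth concern disjoint intervals. So the running time is polynomial.
\qed

\subsection{From Chains to Tokens}
Let $\alpha=5w^23^w$.

\begin{lemma}
\label{lem:tokens}
Let $\phi$ be a unit flow between distinct vertices $s$ and $t$ of $G$. We can find in polynomial time a sequence of tokens whose ends form a walk from $s$ to $t$, together with unit flows for them whose sum is at most $\alpha\phi$.
\end{lemma}
\proof
Let $x$ be a lowest node such that the random path of $\phi$ lies in $G_x$ with probability at least $1/2$. Conditioning on this event gives a unit flow between $s$ and $t$ in $G_x$ with load at most $2\phi$. If $x$ is a leaf, a single token at $x$ suffices. Suppose that $x$ is internal. We move $s$ to a vertex $s'\in X_x$ as follows.

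If $s\in X_x$, let $s'=s$. Otherwise, $s$ lies in a child $G_y$. By the choice of $x$, the random path leaves $G_y$ with probability more than $1/2$. Condition on this event; the resulting flow $\phi'$ has load at most $2\phi$. Let $x_1,\ldots,x_m=y$ be the path in the decomposition from a leaf incident to $s$ up to $y$.

For a path of $\phi'$, let $y_0=s$, and let $y_j$ be the last vertex of its longest initial part contained in $G_{x_j}$. This part may consist of $s$ alone. The next edge of the path lies outside $G_{x_j}$, so $y_j\in\partial_{x_j}$. The subpaths from $y_{j-1}$ to $y_j$ are edge-disjoint, and the $j$th one lies in $G_{x_j}$. The sequences $(y_0,\ldots,y_m)$ form a bundle of width $w$, whose layers are $\{s\}$ and disjoint copies of $\partial_{x_1},\ldots,\partial_{x_m}$.

Apply Lemma \ref{lem:chain} to obtain a chain from $s$ to a vertex $s'\in\partial_y\subseteq X_x$. Realize each edge of the layered network by the subpaths that gave rise to it, in proportion to their probabilities. A hop at time $j$ then has its ends in $X_{x_j}$ and its flow in $G_{x_j}$. Thus it is a token at $x_j$. These tokens have total load at most $C_w\phi'\leq 2C_w\phi$. Moreover, $y_m=s'$ with probability at least $3^{1-w}$. Conditioning on this event gives a unit flow between $s'$ and $s$ in $G_y$ with load at most $2\cdot3^{w-1}\phi$.

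Move $t$ to a vertex $t'\in X_x$ in the same way. Finally, place a token with ends $s'$ and $t'$ at $x$. Its flow is the concatenation of the flows from $s'$ to $s$, from $s$ to $t$, and from $t$ to $t'$, all of which lie in $G_x$. The total load is at most $(4C_w+4\cdot3^{w-1}+2)\phi\leq\alpha\phi$.
\qed

\section{Routing All the Demands}
\label{sec:main}
We now put the pieces together. Consider a fractional routing with load $f$. Apply Lemma \ref{lem:tokens} to each demand, making it the owner of the resulting tokens. The tokens have flows of total load at most $\alpha f$. Lemma \ref{lem:local} gives each demand $a$ an edge set $H_a$ that connects its end-points, and we route $a$ along any path in $H_a$. The load on each edge $e$ is at most
\begin{eqnarray}
\label{eqn:basic}
\alpha f(e)+4w^3\hmax .
\end{eqnarray}

To replace $\hmax$ by $\hmax(e)$, group the demands into classes, where class $j$ has the heights in $(2^{j-1},2^j]$. Round each class separately, in the subgraph formed by the edges that it uses fractionally. Class $j$ contributes an additive term of at most $4w^32^j$ on $e$, and it does so only if $2^j<2\hmax(e)$. These terms add up to at most $16w^3\hmax(e)$. This proves the main result.

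\begin{theorem}
\label{thm:main}
Let $G$ be a network with a tree decomposition of width $k$. Any fractional routing with load $f$ can be converted, in deterministic polynomial time, into a routing whose load on each edge $e$ is at most
$5(k+1)^23^{k+1}f(e)+16(k+1)^3\hmax(e)$.
\end{theorem}

Next consider congestion minimization. A routing of congestion $\lambda$ sends a demand $a$ only through edges with $h(a)\leq\lambda c(e)$. Let $\lambda^*$ be the least $\lambda$ for which there is a fractional routing of congestion at most $\lambda$ that obeys this restriction. Then $\lambda^*$ is at most the optimal congestion. The restriction changes only at the values $h(a)/c(e)$, so $\lambda^*$ can be computed by solving polynomially many linear programs. The resulting fractional routing has $f(e)\leq\lambda^*c(e)$ and $\hmax(e)\leq\lambda^*c(e)$. Theorem \ref{thm:main} now gives the following.

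\begin{theorem}
\label{thm:congestion}
Congestion minimization on networks of treewidth $k$, with arbitrary heights and capacities, has a deterministic polynomial time algorithm with approximation ratio $O(k^23^k)$.
\end{theorem}

\noindent
{\bf Remark: }Suppose that the capacities and demands are positive integers, and that a fractional routing of congestion $\rho\geq 1$ exists. Splitting the demands into units and applying (\ref{eqn:basic}) gives an integer multiflow of congestion at most $(\alpha+4w^3)\rho$. So the integer flow-cut gap is at most $2^{O(k)}$ times the fractional one. In particular, since networks of bounded pathwidth have a bounded fractional gap \cite{LS}, they have a bounded integer gap.

\section{Throughput Maximization}
\label{sec:throughput}
The input now consists of several networks of treewidth at most $k$, with capacities $c(e)$. Each demand $a$ has a profit $p(a)\geq0$ and a set of accessible networks. A solution selects some demands and routes each in one accessible network. Following \cite{CRS}, we call a pair consisting of a demand and an accessible network a {\em demand instance}. It inherits the height and the profit of the demand.

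The LP relaxation gives each demand instance $d$ a value $x(d)\geq0$ and a unit flow $\phi_d$ in its network. The values of the instances of a demand $a$ add up to a number $x(a)\leq 1$. The load $f(e)=\sum_d h(d)x(d)\phi_d(e)$ must be at most $c(e)$ on every edge. The objective is to maximize $\sum_a p(a)x(a)$. In terms of the flows $x(d)\phi_d$, this is a linear program of polynomial size. We fix an optimal solution, and denote its value by $\LP$. It is an upper bound on the optimal profit.

By Theorem \ref{thm:main}, it suffices to select demands that can be routed {\em fractionally}, each in full.

\subsection{Consistent Path Systems}
A {\em consistent system} in a network chooses one path for each pair of vertices, such that every subpath of a chosen path is chosen. For any non-negative edge lengths, the shortest paths form a consistent system if ties are broken by the secondary lengths $2^1,2^2,\ldots,2^{|E|}$. For a consistent system $R$, let $\load_R(e)$ be the sum of $h(d)x(d)$ over the demand instances of this network whose chosen path contains $e$.

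\begin{lemma}
\label{lem:mixture}
For each network, we can find in polynomial time consistent systems $R$ and weights $\lambda_R\geq0$, adding up to one, such that $\sum_R\lambda_R\,\load_R\leq f$.
\end{lemma}
\proof
Minimize $\theta$ subject to $\sum_R\lambda_R\load_R(e)\leq f(e)+\theta$ for all $e$, where $\lambda$ is a distribution on all the consistent systems. The dual maximizes $\min_R(\ell\cdot\load_R)-\ell\cdot f$ over the lengths $\ell\geq0$ that add up to one. For any $\ell$, the minimum is attained by the shortest path system, and this system costs at most $\ell\cdot f$. So the optimum is at most zero. Shortest paths also give a separation oracle for the dual. Hence the ellipsoid method finds an optimal $\lambda$ of polynomial support \cite{GLS}.
\qed

Let $\calQ$ be a family of paths from one consistent system. Repetitions are allowed, and the copies count as distinct members. The {\em cell} of an edge $e$ is the set of members of $\calQ$ containing $e$. Let $\sigma=50w^4$.

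\begin{lemma}
\label{lem:cells}
The family $\calQ$ has at most $\sigma|\calQ|$ distinct non-empty cells.
\end{lemma}
\proof
For each end-point of each path, mark a leaf of the decomposition incident to it. Call an internal node {\em branching} if both its children have a marked leaf below them. There are at most $2|\calQ|$ marked leaves and at most $2|\calQ|$ branching nodes. For each such leaf or node $y$, go up to the last node $x$ before the next branching node, or to the root if there is none. Call $E(G_x)\setminus E(G_y)$ a {\em region}. The regions partition the unmarked edges.

Fix a region, and let $B=\partial_x\cup\partial_y$. This set contains every vertex of the region that is incident to an edge outside the region. In particular, it contains the end-points of the paths that lie in the region, because of their marked edges. So every maximal subpath of a member of $\calQ$ inside the region has both ends in $B$.

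For an edge $e$ of the region, let $\Pi(e)$ be the set of pairs from $B$ whose chosen path contains $e$. By consistency, a member of $\calQ$ contains $e$ if and only if it contains both the vertices of some pair in $\Pi(e)$. Thus $\Pi(e)$ determines the cell of $e$. There are at most $2w^2$ pairs, and any two chosen paths intersect in a subpath. So $\Pi(e)$ takes at most $4w^2+1$ values along each of their paths, and at most $12w^4$ non-empty values in all. The number of non-empty cells is therefore at most $4|\calQ|\cdot12w^4+2|\calQ|\leq\sigma|\calQ|$.
\qed

\subsection{Sampling}
Let $\calP$ be a family of paths from one consistent system, again with repetitions. Each member tosses $J$ independent fair coins, and it {\em survives} if they all show heads. Let $y(e)$ be the expected number of survivors containing $e$. Let $b=16\ln(10^5\sigma)$.

\begin{lemma}
\label{lem:sample}
There is a polynomial time rule that, given the coins, accepts some of the survivors and has the following properties. (i) Each edge $e$ lies on at most $50(y(e)+b)$ accepted paths. (ii) Conditioned on its survival, each member is accepted with probability at least $9/10$.
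\end{lemma}
\proof
We expose one coin of every member in each of the rounds $j=J,J-1,\ldots,1$. Put
\[
\epsilon_j=2^{-j/3},\qquad B_j=b2^j,\qquad u_j(e)=2^j(y(e)+b)\prod_{i=j+1}^J(1+\epsilon_i).
\]
We construct families $\calP=\calP_J\supseteq\cdots\supseteq\calP_0$ such that at most $u_j(e)$ members of $\calP_j$ contain $e$. This holds for $j=J$. We accept the members of $\calP_0$. Since $\prod_{i\geq1}(1+\epsilon_i)<50$, property (i) will follow.

Consider round $j$. Before exposing its coins, we order $\calP_j$. Define
\[
\pi(m)=\exp\left(-\epsilon_j^2\max\{m,B_j\}/8\right).
\]
Since $\epsilon_j^2B_j\geq8$, we have $m\,\pi(m)\leq B_j\,\pi(B_j)$ for all $m$. For $P\in\calQ\subseteq\calP_j$, let the {\em risk} of $P$ in $\calQ$ be the sum of $\pi(|S|)$ over the distinct cells $S$ of $\calQ$ that contain $P$. By Lemma \ref{lem:cells}, the average risk in $\calQ$ is at most
\[
\theta_j=\sigma B_j\,\pi(B_j)=\sigma\,b2^j\exp\left(-b2^{j/3}/8\right).
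\]
Place a member of least risk last, and order the rest recursively. Then each member $P$ has risk at most $\theta_j$ in the family $\calQ_P$ consisting of $P$ and its predecessors.

Now expose the coins of this round. A member $P$ showing heads is {\em rejected} if, for some edge $e$ of $P$, more than $u_{j-1}(e)$ members of $\calQ_P$ contain $e$ and show heads. Let $\calP_{j-1}$ consist of the members that show heads and are not rejected. Considering the last member of $\calP_{j-1}$ that contains $e$, we see that the bound $u_{j-1}(e)$ holds.

Condition on $P$ showing heads, and fix a cell $S$ of $\calQ_P$ that contains $P$. Let $u$ be the least value of $u_j(e)$ among the edges with this cell. Then $u\geq\max\{|S|,B_j\}$. These edges cause a rejection only if the number of heads among the other members of $S$ exceeds
\[
(1+\epsilon_j)\frac{u}{2}-1\;\geq\;\frac{u}{2}+\frac{\epsilon_ju}{4}.
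\]
By Hoeffding's inequality, this has probability at most $\exp(-\epsilon_j^2u/8)\leq\pi(|S|)$. So $P$ is rejected in round $j$ with probability at most $\theta_j$. The remaining coins of $P$ play no role in this round, so the bound also holds conditioned on its survival.

Finally, write $t_j=b2^{j/3}$. We have $b2^j\leq t_j^3\leq10^4e^{t_j/16}$ and $t_j\geq b(1+j/5)$. Therefore,
\[
\sum_{j\geq1}\theta_j\;\leq\;10^4\sigma\sum_{j\geq1}e^{-t_j/16}\;\leq\;10^4\sigma\, e^{-b/16}\;=\;\frac1{10}.
\]
This proves (ii).
\qed

\subsection{Overall Algorithm}
Fix a parameter $0<\rho\leq1$. Let $N=2^J$ be the least power of two that is at least the number of demand instances. Make $\lceil N\rho\,x(d)\rceil$ copies of each demand instance $d$, and let each copy toss $J$ coins. Group the copies into classes, where class $i\geq0$ has the heights in $(2^{-i-1}\hmax,2^{-i}\hmax]$.

For each network, each system $R$ given by Lemma \ref{lem:mixture} and each class, give the copies their chosen paths in $R$ and apply Lemma \ref{lem:sample}. All these applications use the {\em same} coins. Call a copy {\em good} if the systems accepting it have total weight at least $1/2$. We select each demand that has a good copy, and schedule it on the network of one such copy.

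Let us first bound the profit. Conditioned on survival, the systems that do not accept a copy have expected weight at most $1/10$. By Markov's inequality, each copy is good with probability at least $0.8/N$. Any two copies are both good with probability at most $1/N^2$. A demand $a$ has at least $m=\lceil N\rho\,x(a)\rceil$ copies, and $m\leq N$. Applying inclusion--exclusion to $m$ of them, we get
\begin{eqnarray}
\label{eqn:select}
\Pr[\mbox{$a$ is selected}]\;\geq\;\frac{0.8\,m}{N}-\frac{m^2}{2N^2}\;\geq\;0.3\,\rho\,x(a).
\end{eqnarray}

We next bound the load. Route each selected demand fractionally, using the systems that accepted its good copy in proportion to their weights. A system $R$ then receives a fraction of at most $2\lambda_R$. Let $y_{R,i}(e)$ be the value of $y(e)$ for the system $R$ and the class $i$. Each demand instance $d$ has at most $\rho\,x(d)+1/N$ survivors in expectation, so
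\[
\sum_i2^{-i}\hmax\,y_{R,i}(e)\;\leq\;2\rho\,\load_R(e)+2\hmax .
\]
By Lemmas \ref{lem:mixture} and \ref{lem:sample}, for every outcome of the coins, the fractional load on $e$ is at most
\[
2\sum_R\lambda_R\sum_i2^{-i}\hmax\cdot50\left(y_{R,i}(e)+b\right)\;\leq\;200\left(\rho\,c(e)+(b+1)\hmax\right).
\]
Apply Theorem \ref{thm:main} in each network. The selected demands obtain single paths, and the load on each edge $e$ is at most
\begin{eqnarray}
\label{eqn:final}
\Lambda\left(\rho\,c(e)+\hmax\right),\qquad\mbox{where}\quad\Lambda=200\,\alpha(b+1)+16w^3=2^{O(k)}.
\end{eqnarray}

We use (\ref{eqn:select}) and (\ref{eqn:final}) in two ways. First, take $\rho=1$ and run the algorithm $r$ times independently, where $r$ is the least integer with $0.7^r\leq\epsilon$. Keep one path for each demand selected in some run. By concavity, a demand $a$ is routed with probability at least
\[
1-(1-0.3\,x(a))^r\;\geq\;(1-\epsilon)\,x(a),
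\]
and the loads grow by a factor of at most $r$. Secondly, take $\rho=1/(2\Lambda)$. If $\hmax\leq c_{\min}/(2\Lambda)$, then (\ref{eqn:final}) is at most $c(e)$, and the expected profit is at least $0.15\,\LP/\Lambda$. We have proved the following theorem.

\begin{theorem}
\label{thm:throughput}
Consider throughput maximization on any number of networks of treewidth at most $k$, with arbitrary profits, heights, capacities and access sets. There is a number $\Lambda=2^{O(k)}$ for which randomized polynomial time algorithms achieve the following.
\begin{itemize}
\item[(i)] If $\hmax\leq c_{\min}$, then for any $0<\epsilon\leq1/2$, the expected profit is at least $(1-\epsilon)\LP$ and the congestion is always $O(\Lambda\log(1/\epsilon))$.
\item[(ii)] If $\hmax\leq c_{\min}/(2\Lambda)$, then the expected profit is at least $\LP/(7\Lambda)$ and no capacity is violated.
\end{itemize}
\end{theorem}

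\end{document}
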